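\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}

\title{Unirational varieties with prescribed degree of irrationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

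\begin{document}

\begin{abstract}
\noindent We construct, for every $n\geq 3$, a unirational complex $n$-fold whose degree of irrationality is exactly $2^{n-2}$ and, for $n$ even, one for which it is exactly $6^{n/2-1}$. In particular, we obtain rationally connected fourfolds with degree of irrationality $4$ and $6$. The same construction realizes every positive integer as the degree of irrationality of a unirational variety.
\end{abstract}
\maketitle

\section{Introduction}

\noindent In the last decade much work has been devoted to measuring how far a variety is from being rational. The basic invariant, introduced in \cite{MH}, is the \emph{degree of irrationality} $\irr(X)$ of an $n$-dimensional complex variety $X$: the least degree of a dominant rational map $X\dashrightarrow\PP^n$. Lower bounds usually come from holomorphic forms, and this is how $\irr(X)$ is computed in \cite{BDELU} for very general hypersurfaces of large degree. A rationally connected variety has no such forms, and here much less is known.

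Since a map of degree two gives a birational involution, the theorem of \cite{IM} implies that a general quartic threefold has degree of irrationality $3$; other rigid Fano threefolds are treated in \cite{CP}. Maps of higher degree need not be Galois, so this argument stops at $3$. The difficulty is stressed in the survey \cite{CM}, where it is asked which obstructions to rationality can be turned into obstructions to maps of low degree.

The first rationally connected varieties with $\irr\geq4$ were found in \cite{CS}. By reduction to positive characteristic, it is shown there that a very general Fano hypersurface of fixed index and large dimension $n$ satisfies $\irr\geq\sqrt n/4$. The method was adapted to complete intersections in \cite{BY} and has just been sharpened in \cite{Fi}. For Fano hypersurfaces the bound of \cite{Fi} is still of order $\sqrt n$, and it first reaches $4$ in dimension $14$. These results leave three questions open. How fast can the degree of irrationality of a rationally connected variety grow with the dimension? Can it exceed $3$ in low dimension? Which values does it take, in particular on unirational varieties?

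\medskip
\noindent In this paper we compute the degree of irrationality of certain towers of norm varieties. Let $q_1,\dots,q_k$ be integers, each of which is either a prime or $6$, and let $\varphi$ be the Euler function. We construct a smooth projective unirational variety $X$ with
\begin{equation}\label{main}
\dim X=2+\varphi(q_1)+\dots+\varphi(q_k),\qquad \irr(X)=q_1\cdots q_k .
\end{equation}
This is Theorem \ref{thmmain}. It shows that the growth is at least exponential, that the values $4$ and $6$ occur on fourfolds, and that every positive integer occurs on a unirational variety. If all the $q_j$ equal $2$, then $X$ is birationally a tower of conic bundles over the plane. Its function field has index two in a purely transcendental extension of $\CC$, while all its purely transcendental subfields have index at least $2^{\dim X-2}$.

The obstruction we use descends from the theorem of Sarkisov \cite{Sa} on conic bundles with large discriminant, variants of which appear in \cite{Ch,Ko2}. We need it for fibrations whose fibres are arbitrary rationally connected varieties, and we obtain it in this generality from the boundedness theorems of Birkar \cite{Bi1,Bi2}. As a by-product, for any given $m_0$ we can arrange that $\irr(X\times\PP^m)=\irr(X)$ for all $m\leq m_0$. Let us mention that the irrationality of $X\times\PP^1$ has been proved for a class of threefold conic bundles in \cite[Theorem 8.1]{CKPZ} by means of quantum cohomology.

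\medskip
\noindent The proof compares the tower with a given map $X\dashrightarrow\PP^n$ of low degree through the diagram
\begin{equation}\label{bigdiagram}
\begin{tikzcd}
X\arrow[dashed]{r} & Y_j\arrow[dashed]{r}\arrow{d} & Y_{j-1}\arrow{r}{f}\arrow{d}{\pi} & \PP^n\\
 & X_j\arrow[dashed]{r} & X_{j-1} & \Delta_j\arrow[hook']{l}
\end{tikzcd}
\end{equation}
which, when $q_j$ is a prime, is to be read as follows.
\begin{itemize}
\item $X_0=\PP^2$, $X_k=X$, and $X_j$ is given over $X_{j-1}$ by a norm equation of degree $q_j$ which degenerates along a smooth divisor $\Delta_j$ of very large degree.
\item $Y_j$ is a smooth model of the image of $X$ in $\PP^n\times X_j$, and $f,\pi$ are the two projections of $Y_{j-1}$.
\item If the degree of $Y_j\dashrightarrow Y_{j-1}$ is prime to $q_j$, then $\pi$ degenerates along $\Delta_j$ too. This forces the preimage of a general line under $f$ to have large genus.
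\item The pair $(f,\pi)$ is birational onto its image, so Castelnuovo's inequality says that the same genus is small.
\end{itemize}
Hence each floor of the tower contributes its own factor $q_j$ to the degree of the map.

In Section \ref{sectowers} we describe the towers and prove the upper bound for $\irr(X)$. In Section \ref{secmori} we bound the degenerate locus of a Mori fibre space. This estimate is extended in Section \ref{secadjoint} to all rationally connected fibrations. Section \ref{secirr} combines it with Castelnuovo's inequality to prove (\ref{main}).

\section{The description of the towers}\label{sectowers}

\noindent We work over $\CC$. A \emph{contraction} is a surjective morphism with connected fibres between normal projective varieties. The degenerations relevant to us are expressed by the following notion, which comes from \cite{Sk}.

\begin{defn}
Let $\pi:Z\to B$ be a contraction and let $E\subset Z$, $D\subset B$ be prime divisors with $\pi(E)=D$. We say that $E$ is \emph{split} over $D$ if a uniformizer of $\cO_{B,D}$ vanishes to order one along $E$ and $\CC(D)$ is algebraically closed in $\CC(E)$.
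\end{defn}

\noindent Note that if $E$ is split over $D$ and $D$ is split over $D'$, then $E$ is split over $D'$.

Fix a variable $x$ and a compatible system of roots of $x$. If $\KK$ is a field in which $\CC(x)$ is algebraically closed, we write $\KK^{(q)}=\KK(x^{1/q})$. This is a cyclic extension of degree $q$. In this section $\KK$ is such a field, finitely generated and of transcendence degree at least two over $\CC$, and $q$ is either a prime or $6$.

\begin{defn}
For each prime $p$ dividing $q$ choose a non-zero $g_p\in\KK^{(q/p)}$. If $q=6$, assume that $g_2$ and $g_3$ have norm $1$ in $\KK$. The associated \emph{floor of type $q$} is the $\KK$-scheme
\[
F=\{y\in\KK^{(q)} : \Nm_{\KK^{(q)}/\KK^{(q/p)}}(y)=g_p\ \text{ for all primes } p\mid q\}\subset\mathbb A^q_\KK .
\]
\end{defn}

\noindent For $q=2$ this is a conic. For $q=6$ it is the complement of the lines in a del Pezzo surface of degree six, see \cite{CKM}.

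\begin{lemm}\label{floor}
Over $\KK^{(q)}$ the scheme $F$ is isomorphic to $\mathbb G_m^{\varphi(q)}$. Over $\KK$ it has a dominant rational map of degree at most $q$ to $\PP^{\varphi(q)}$.
\end{lemm}
\begin{proof}
Over $\KK^{(q)}$ the conjugates of $y$ are linear coordinates on $\mathbb A^q$. If $q$ is a prime, the equation becomes $y_1\cdots y_q=g_q$. If $q=6$, the equations become
\[
y_{1j}y_{2j}=c_j\quad(j=1,2,3),\qquad y_{i1}y_{i2}y_{i3}=b_i\quad(i=1,2),
\]
with $c_1c_2c_3=b_1b_2=1$. Then $u=y_{11}$ and $v=y_{12}$ are free invertible parameters, and the six coordinates are constant multiples of $u^{\pm1},v^{\pm1},(uv)^{\pm1}$. In both cases the closure of $F$ in $\PP^q$ has degree $q$, and a general linear projection defined over $\KK$ gives the required map.
\end{proof}

\begin{defn}
Let $p$ be a prime dividing $q$ and $B$ a smooth projective model of $\KK^{(q/p)}$. We say that $F$ is \emph{$p$-ramified} along a prime divisor $\Delta\subset B$ if $\ord_\Delta(g_p)=1$, the function $\xi=x^{p/q}$ is a unit along $\Delta$, and $\xi|_\Delta$ is not a $p$-th power in $\CC(\Delta)$.
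\end{defn}

\begin{lemm}\label{existence}
For each prime $p\mid q$ let $B_p$ be a smooth projective model of $\KK^{(q/p)}$ and $A_p$ a very ample divisor on it. Then there is a floor of type $q$ which, for each $p$, is $p$-ramified along a smooth irreducible member of $|A_p|$.
\end{lemm}
\begin{proof}
Let $\Delta\in|A_p|$ be general. It is smooth and irreducible, and $\xi$ is a unit along it. Since $\dim B_p\geq2$, its preimage in the normalization of $B_p$ in $\KK^{(q)}$ is irreducible by Bertini's theorem. Thus $\xi|_\Delta$ is not a $p$-th power. If $q=p$, we take for $g_p$ any uniformizer of $\Delta$.

If $q=6$, let $\sigma$ generate the Galois group of $\KK^{(q/p)}$ over $\KK$. It is a non-trivial birational automorphism of $B_p$, so it does not preserve a general $\Delta$. By weak approximation there is $h$ with $\ord_\Delta(h)=1$ and $\ord_\Delta(\sigma h)=0$. We take $g_p=h/\sigma h$, which has norm $1$.
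\end{proof}

\begin{lemm}\label{divisibility}
Let $F$ be $p$-ramified along $\Delta\subset B$. Let $\KK\subset\LL\subset\LL'$ be finitely generated fields such that $\KK$ is algebraically closed in $\LL'$, the extension $\LL'/\LL$ is finite, and $F(\LL')\neq\emptyset$. If a smooth projective model $Y\to B$ of $\LL^{(q/p)}$ contains a divisor $E$ split over $\Delta$, then $p$ divides $[\LL':\LL]$.
\end{lemm}
\begin{proof}
Put $d=[\LL':\LL]$; this degree does not change when we adjoin roots of $x$. By assumption $g_p$ is a norm from $\LL'^{(q)}$ to $\LL'^{(q/p)}$. By transitivity of the norm, $g_p^d$ is a norm from $\LL^{(q)}=\LL^{(q/p)}(\xi^{1/p})$ to $\LL^{(q/p)}$. Since $E$ is split, $\ord_E(g_p)=1$ and $\xi|_E$ is not a $p$-th power. So the valuation $\ord_E$ is inert in $\LL^{(q)}$, and its value on any norm is divisible by $p$. This applies to $\ord_E(g_p^d)=d$.
\end{proof}

\begin{defn}
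A \emph{tower of type $(q_1,\dots,q_k)$} is a chain of fields $\KK_0\subset\dots\subset\KK_k$, where $\KK_0=\CC(x,z)$ and $\KK_j$ is the function field of a floor $F_j$ of type $q_j$ over $\KK_{j-1}$. Its \emph{total space} is a smooth projective model $X$ of $\KK_k$.
\end{defn}

\noindent The floors are geometrically integral, so each $\KK_j$ is algebraically closed in $\KK_k$ and the definition makes sense.

\begin{prop}\label{upper}
Let $e$ be the least common multiple of the $q_j$. Then $\KK_k^{(e)}$ is purely transcendental over $\CC$ and over each $\KK_j^{(e)}$. In particular $X$ is unirational. Moreover $\dim X=2+\sum\varphi(q_j)$ and $\irr(X)\leq q_1\cdots q_k$.
\end{prop}
\begin{proof}
The fields $\KK_0$ and $\KK_0^{(e)}$ are purely transcendental over $\CC$. All assertions now follow by applying Lemma \ref{floor} to one floor after the other.
\end{proof}

\section{Non-split fibres of Mori fibre spaces}\label{secmori}

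\noindent The goal of this section is Proposition \ref{onestep}, which bounds the non-split locus of a Mori fibre space. We follow the terminology of \cite{KM}. Divisors have rational coefficients unless stated otherwise, and a pair is \emph{$\varepsilon$-lc} if its boundary is effective and all its log discrepancies are at least $\varepsilon$. We write $D\succeq D'$ if $D-D'$ is pseudoeffective. Between $\QQ$-factorial projective varieties, this relation is preserved by pullback along surjective morphisms and by pushforward along birational contractions.

We shall use three known theorems. The first is \cite[Theorems 1.1 and 1.8]{Bi1}.

\begin{thm}\label{bab}
The $\varepsilon$-lc Fano varieties $F$ of dimension at most $n$ form a bounded family. There is $\eta=\eta(n,\varepsilon)\in(0,1)$ such that $(F,\Theta+\eta D)$ is klt whenever $(F,\Theta)$ is $\varepsilon$-lc, $D\geq0$ and $\Theta\sim_\QQ D\sim_\QQ-K_F$.
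\end{thm}

\noindent We may and do assume that $1/\eta$ is an integer. Next, let $\psi:S\to Z$ be a contraction and $(S,\Theta)$ a klt pair with $K_S+\Theta\sim_\QQ0$ over $Z$. The canonical bundle formula \cite{Am} reads
\begin{equation}\label{cbf}
K_S+\Theta\sim_\QQ\psi^*(K_Z+B_Z+M_Z).
\end{equation}
Here $M_Z$ is the pushforward of a nef divisor on a resolution of $Z$. The coefficient of a prime divisor $D$ in $B_Z\geq0$ is $1-t_D$, where $t_D$ is the log canonical threshold of $\psi^*D$ with respect to $(S,\Theta)$ over the generic point of $D$. The second theorem is \cite[Theorem 1.1]{Bi2}.

\begin{thm}\label{shokurov}
If moreover $(S,\Theta)$ is $\varepsilon$-lc, $\dim S\leq n$ and $-K_S$ is big over $Z$, then the generalized pair $(Z,B_Z+M_Z)$ is generalized $\varepsilon'$-lc for some $\varepsilon'=\varepsilon'(n,\varepsilon)>0$.
\end{thm}

\noindent The third is the positivity of direct images \cite{BP,PT}, as formulated in \cite[Theorem 2.2(1)]{CCM}.

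\begin{thm}\label{direct}
Let $g:T\to U$ be a contraction of smooth projective varieties, $\theta$ a smooth closed $(1,1)$-form on $U$, and $k$ a positive integer. Let $L$ be a line bundle on $T$ with a singular metric $h$ of curvature at least $g^*\theta$. Assume that the restriction of $h^{1/k}$ to a general fibre has trivial multiplier ideal. Then, on its locally free locus, $g_*\cO(kK_{T/U}+L)$ has a singular metric of curvature at least $\theta\otimes\mathrm{Id}$ in the sense of Griffiths.
\end{thm}

\noindent Let us first restate Theorem \ref{direct} for singular varieties. An open set is called \emph{big} if its complement has codimension at least two.

\begin{lemm}\label{positivity}
Let $Z$ be a normal $\QQ$-factorial projective variety and $Z^\circ$ a smooth big open subset. Let $\psi:S\to Z^\circ$ be a projective morphism from a normal variety, with geometrically integral generic fibre. Let $\Gamma\geq0$ be a divisor on $S$, $N$ an integral divisor on $S$, and $P$ a divisor on $Z$ such that
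\[
N\sim_\QQ k(K_{S/Z^\circ}+\Gamma)+\psi^*P
\]
for a positive integer $k$. Assume that on the generic fibre $N$ is Cartier and $(S,\Gamma)$ is klt. If $Q$ is an integral divisor on $Z$ and there is a non-zero map $(\psi_*\cO(N))^{\otimes j}\to\cO_{Z^\circ}(Q)$ with $j\geq1$, then $Q\succeq jP$.

In particular, if $(S,\Gamma)$ is klt on the generic fibre and $K_{S/Z^\circ}+\Gamma\sim_\QQ\psi^*R$, then $R\succeq0$.
\end{lemm}
\begin{proof}
Take a resolution $U\to Z$ which is an isomorphism over $Z^\circ$, and a contraction $g:T\to U$ with $T$ smooth such that $\mu:g^{-1}(Z^\circ)\to S$ is a log resolution. Let $P_U$ be the pullback of $P$. On the generic fibre write $K_T+\Gamma^+-\Gamma^-=\mu^*(K_S+\Gamma)$, with $\Gamma^\pm$ effective and without common components, and put
\[
N_1=\mu^*N+\lceil k\Gamma^-\rceil,\qquad \Gamma_1=\Gamma^+-\Gamma^-+\tfrac1k\lceil k\Gamma^-\rceil .
\]
The divisor $\Gamma^-$ is $\mu$-exceptional, and the coefficients of $\Gamma_1$ lie in $[0,1)$. Extend $N_1$ and $\Gamma_1$ to $T$ by taking closures and adding the strict transforms of the vertical parts of $N$ and $\Gamma$. Then
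\[
N_1\sim_\QQ k(K_{T/U}+\Gamma_1)+g^*P_U+G,
\]
where each component of $G$ is vertical and is either $\mu$-exceptional or lies over $U\setminus Z^\circ$.

Set $N_2=N_1+\lceil-G\rceil$ and $\Gamma_2=\Gamma_1+\frac1k(G+\lceil-G\rceil)\geq0$. Then $N_2-kK_{T/U}\sim_\QQ k\Gamma_2+g^*P_U$. So Theorem \ref{direct} applies to $\mathcal G=g_*\cO(N_2)$, with $\theta$ a smooth form in the class of $P_U$. Over $Z^\circ$ the sheaf $\mathcal G$ is a subsheaf of $\psi_*\cO(N)$ of the same rank. We therefore get a non-zero map $\mathcal G^{\otimes j}\to\cO_U(Q_U)$ for some divisor $Q_U$ with pushforward $Q$. The induced singular metric on $\cO_U(Q_U)$ has curvature at least $j\theta$ on a big open set, hence everywhere. Thus $Q_U\succeq jP_U$ and $Q\succeq jP$. The last assertion is the case $N=0$, $Q=0$, $P=-R$, $k=j=1$.
\end{proof}

\noindent For the rest of the section we fix $n$ and $\varepsilon\in(0,1]$. We consider a Mori fibre space $\psi:S\to Z$ with $S$ projective, $\QQ$-factorial and of dimension at most $n$, together with an $\varepsilon$-lc pair $(S,\Theta)$ such that
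\begin{equation}\label{setting}
K_{S/Z}+\Theta\sim_\QQ\psi^*\Lambda .
\end{equation}
Recall that $Z$ is $\QQ$-factorial. Since the relative Picard number is one, every vertical prime divisor is the support of a pullback. So there is exactly one prime divisor $S_D$ over each prime divisor $D\subset Z$. By Lemma \ref{positivity} we have $\Lambda\succeq0$.

We denote by $F$ a general fibre, which is an $\varepsilon$-lc Fano variety, and we put $\cE_j=\psi_*\cO(-jK_{S/Z})$. These sheaves are considered on a smooth big open set $Z^\circ$ over which $\psi$ is flat and the finitely many $\cE_j$ in use are locally free. The next lemma gives two lower bounds for $\Lambda$; the second uses the fibre product method of Viehweg \cite{Vi}.

\begin{lemm}\label{thresholds}
\emph{(a)} If $V$ is a divisor on $Z$ and $\Theta\succeq\psi^*V$, then $\Lambda\succeq\eta(n,\varepsilon)V$.

\emph{(b)} If $j\geq1$ and $\cE_j$ has rank $\rho\geq1$, then $\dfrac{j\rho}{\eta(\rho n,\varepsilon)}\,\Lambda\succeq\det\cE_j$.
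\end{lemm}
\begin{proof}
(a) Choose $G$ on $Z$ such that $A=-K_{S/Z}+\psi^*G$ is ample. For rational $\lambda>0$ the divisor $\Theta-\psi^*V+\lambda A$ is big, so it is $\QQ$-linearly equivalent to $(1+\lambda)D$ with $D\geq0$. The boundary $\Gamma=(1-\eta)\Theta+\eta D$ is klt on $F$ by Theorem \ref{bab}, and
\[
K_{S/Z}+\Gamma\sim_\QQ\psi^*\Big((1-\eta)\Lambda+\frac{\eta}{1+\lambda}(\Lambda-V+\lambda G)\Big).
\]
We apply Lemma \ref{positivity} and let $\lambda$ tend to $0$.

(b) The $\rho$-fold fibre product of $S$ over $Z^\circ$ is flat with integral generic fibre, so it is integral. Let $\psi':S'\to Z^\circ$ be its normalization, with projections $p_i:S'\to S$. Each vertical prime divisor of $S'$ dominates one of the $S_D$ under every $p_i$, and $S$ is smooth at the generic point of $S_D$. At the corresponding point the fibre product is thus Gorenstein, and its relative dualizing sheaf is the product of those of the factors. Hence
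\[
K_{S'/Z^\circ}+C\sim_\QQ\sum p_i^*K_{S/Z},
\]
where the conductor $C$ is effective and vertical.

For a local basis $s_1,\dots,s_\rho$ of $\cE_j$ the determinant $\det(p_i^*s_l)$ is non-zero. It defines an effective divisor $D$ with $jD\sim_\QQ-j\sum p_i^*K_{S/Z}-\psi'^*\det\cE_j$. The general fibre of $\psi'$ is the Fano variety $F^\rho$. On it the boundary $\sum p_i^*\Theta$ is $\varepsilon$-lc, as one sees on a product of log resolutions. Therefore, with $\eta'=\eta(\rho n,\varepsilon)$, the boundary $\Gamma=C+(1-\eta')\sum p_i^*\Theta+\eta'D$ is klt on $F^\rho$, and
\[
K_{S'/Z^\circ}+\Gamma\sim_\QQ\psi'^*\Big((1-\eta')\rho\Lambda-\frac{\eta'}{j}\det\cE_j\Big).
\]
We conclude by Lemma \ref{positivity} and $\Lambda\succeq0$.
\end{proof}

\noindent By Theorem \ref{bab} we can fix $m=m(n,\varepsilon)$ such that $-mK_F$ is very ample. It embeds $F$ in some $\PP^{h-1}$, and there are finitely many possibilities for $h$ and for the Hilbert polynomial. Let $d=\dim F$ and let $v=(-mK_F)^d$ be the degree. The following lemma detects split divisors through this embedding.

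\begin{lemm}\label{local}
Let $e\geq v/\varepsilon$ be an integer and $D\subset Z$ a prime divisor with $\psi^*D=S_D$. Let $\cF\subset\PP(\cE_m)$ be the closure of the generic fibre of $\psi$, and $\cF_0$ its fibre over the generic point of $D$. Assume that $\cF_0$ is geometrically integral and that $\Sym^e\cE_m\to\cE_{me}$ is surjective at the generic point of $D$. Then $S_D$ is split over $D$.
\end{lemm}
\begin{proof}
We work over the ring $\cO_{Z,D}$, with uniformizer $t$ and residue field $\kappa=\CC(D)$. The scheme $\cF$ is flat, with normal generic fibre and integral special fibre, so it is normal. Let $w=\ord_{S_D}$. If $w=\ord_{\cF_0}$, then $\CC(S_D)=\kappa(\cF_0)$ and we are done. Otherwise the centre $G$ of $w$ on $\cF$ is a proper subvariety of $\cF_0$, and we shall derive a contradiction.

\smallskip
\noindent\textbf{Claim.} A form of degree at most $e$ over $\kappa$ which vanishes on $G$ vanishes on $\cF_0$.

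\smallskip
\noindent Choose $s_0\in\cE_m$ not vanishing on $G$. After multiplying the form by a power of $s_0$, we may assume that it has degree $e$. Lift it to $s\in\Sym^e\cE_m$. Then $w(s/s_0^e)>0$, so $s$ vanishes along $S_D$ as a section of $-meK_{S/Z}$. Since $\psi^*D=S_D$, its image lies in $t\cE_{me}$. By surjectivity, $s-ts'$ vanishes on $\cF$ for some $s'\in\Sym^e\cE_m$. This proves the claim.

\smallskip
Choose general linear forms $u_0,\dots,u_{d+1}$ over $\kappa$. The first $d+1$ of them give a finite map $\tau:\cF_0\to\PP^d_\kappa$. Together they give a finite birational map onto a hypersurface $\{f=0\}$ of degree $v$. The form $\partial f/\partial u_{d+1}$ has degree $v-1$ and does not vanish on $\cF_0$, so by the claim it does not vanish on $G$. Where this form is non-zero, the hypersurface is \'etale over $\PP^d_\kappa$, hence normal, hence isomorphic to $\cF_0$. Thus $\tau$ is \'etale at the generic point of $G$, and both $\cF_0$ and $\cF$ are regular there.

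Over $\cO_{Z,D}$ we have $K_S+\Theta\sim_\QQ0$. So $(S,\Theta)$ has the same log discrepancies as $(\cF,\Theta^h+b\cF_0)$, where $\Theta^h$ is the closure of the restriction of $\Theta$ to the generic fibre and $b$ is a rational number. As $(S,\Theta)$ is $\varepsilon$-lc, we have $1-b\geq\varepsilon$. Let $\alpha$ be the log discrepancy of $w$ with respect to $(\cF,\cF_0)$. It is a positive integer by the regularity just proved. The log discrepancy of $w$ with respect to $(S,\Theta)$ is at most $1$ and $w(t)=1$, so
\[
1\geq\alpha-w(\Theta^h)+(1-b),\qquad\text{whence}\qquad w(\Theta^h)\geq\alpha-1+\varepsilon\geq\varepsilon\alpha .
\]
Consequently $(\cF,\cF_0+\varepsilon^{-1}\Theta^h)$ is not plt at the generic point of $G$.

Let $\Xi$ be the specialization to $\cF_0$ of the cycle $\varepsilon^{-1}\Theta^h$. It is effective, of degree $v/(m\varepsilon)\leq e$. By inversion of adjunction \cite[Theorem 5.50]{KM}, the pair $(\cF_0,\Xi)$ is not klt at the generic point of $G$. There $\tau$ is \'etale and $\tau^*\tau_*\Xi\geq\Xi$, so the multiplier ideal $\mathcal J$ of $\tau_*\Xi$ vanishes along $\tau(G)$. By Nadel vanishing $H^i(\PP^d_\kappa,\mathcal J(e-i))=0$ for $i>0$, so $\mathcal J(e)$ is globally generated (compare \cite[Section 10.1]{La}). We obtain a non-zero form of degree $e$ in $u_0,\dots,u_d$ vanishing on $G$, against the claim.
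\end{proof}

\noindent We now read off the non-split locus from the Hilbert scheme, in the spirit of the ampleness lemma of \cite{Ko1}.

\begin{lemm}\label{nonsplit}
There is $c=c(n,\varepsilon)>0$ with the following property. If $V\subset Z$ is a reduced divisor and $S_D$ is non-split for every component $D$ of $V$, then $\Lambda\succeq cV$.
\end{lemm}
\begin{proof}
Write $V=V'+V''$, where $V''$ consists of the components with $\psi^*D=S_D$. For a component $D$ of $V'$ the fibre is multiple, so $t_D\leq\frac12$. Hence (\ref{cbf}) gives $\Lambda\succeq\frac12V'$.

To treat $V''$, fix an integer $e\geq v/\varepsilon$, depending only on $n$ and $\varepsilon$, which is at least the Gotzmann number of each of our Hilbert polynomials and is so large that $\Sym^eH^0(F,-mK_F)\to H^0(F,-meK_F)$ is always surjective. Let $\rho$ be the rank of $\cE_{me}$. The Hilbert scheme of $\PP^{h-1}$ containing $[F]$ embeds in the Grassmannian of $\rho$-dimensional quotients of $\Sym^e\CC^h$. The subschemes which are not geometrically integral form a closed $GL_h$-invariant subset $\mathcal B$. Fix $b\geq1$, depending only on $n$ and $\varepsilon$, such that $\mathcal B$ is the zero locus of the space
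\[
I\subset\Sym^b\textstyle\bigwedge^\rho\Sym^e\CC^h
\]
of all forms of degree $b$ in the Pl\"ucker coordinates which vanish on $\mathcal B$. As a $GL_h$-module, $I$ is a quotient of $(\CC^h)^{\otimes j}$ with $j=b\rho e$. Passing to the associated bundles we get a map
\[
\Phi:\cE_m^{\otimes j}\longrightarrow I(\cE_m)\subset\Sym^b\textstyle\bigwedge^\rho\Sym^e\cE_m\longrightarrow(\det\cE_{me})^{\otimes b}.
\]
It is non-zero because $F$ is integral.

Let $D$ be a component of $V''$. If $\Sym^e\cE_m\to\cE_{me}$ is not surjective at the generic point of $D$, its $\rho$-th exterior power vanishes along $D$, and so does $\Phi$. If it is surjective, it defines the $\cO_{Z,D}$-point of the Grassmannian given by the flat family $\cF$. Then $[\cF_0]\in\mathcal B$ by Lemma \ref{local}, and again $\Phi$ vanishes along $D$. Thus $\Phi$ takes values in $\cO(b\det\cE_{me}-V'')$.

Put $l=1/\eta(n,\varepsilon)$. The boundary $(1+1/l)\Theta$ is klt on $F$ by Theorem \ref{bab}, and (\ref{setting}) gives
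\[
-mK_{S/Z}\sim_\QQ ml\big(K_{S/Z}+(1+1/l)\Theta\big)-m(l+1)\psi^*\Lambda .
\]
So Lemma \ref{positivity}, applied to $\Phi$, yields $b\det\cE_{me}+jm(l+1)\Lambda\succeq V''$. By Lemma \ref{thresholds}(b) we get $C\Lambda\succeq V''$, with $C$ depending only on $n$ and $\varepsilon$. Averaging this with $\Lambda\succeq\frac12V'$ ends the proof.
\end{proof}

\begin{prop}\label{onestep}
For every rational $a>0$ there is a rational $a'=a'(n,\varepsilon,a)\in(0,1]$ with the following property. Let $V\subset Z$ be a reduced divisor and let $V_S$ be the sum of the prime divisors of $S$ which are split over a component of $V$. If $\Theta\succeq aV_S$, then $\Lambda\succeq a'V$.
\end{prop}
\begin{proof}
Write $V=V_1+V_2$, where $V_1$ consists of the components $D$ with $S_D$ split. Then $\psi^*V_1=V_S$, so $\Lambda\succeq\eta aV_1$ by Lemma \ref{thresholds}(a). By Lemma \ref{nonsplit} we also have $\Lambda\succeq cV_2$. We take the average of the two inequalities.
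\end{proof}

\section{The positivity of adjoint divisors}\label{secadjoint}

\noindent Here we pass to an arbitrary rationally connected fibration by decomposing it into Mori fibre spaces. Such decompositions are used for boundedness questions in \cite{DS,Bi2}. We begin with a standard consequence of \cite{BCHM}.

\begin{lemm}\label{mmp}
Let $Z\to B$ be a contraction with $Z$ $\QQ$-factorial, and let $\Theta_0,\Theta_1\geq0$ be such that $(Z,\Theta_0+\Theta_1)$ is klt. Assume that, over $B$, the divisor $\Theta_1$ is big and $K_Z+\Theta_0+\Theta_1$ is pseudoeffective, while $K_Z+\Theta_0$ is not. Then there are a rational $t\in(0,1]$, a birational contraction $Z\dashrightarrow S$ and a Mori fibre space $\psi:S\to Z'$ over $B$, such that the following holds for $\Theta=\Theta_0+t\Theta_1$ and its pushforward $\Theta_S$:
\begin{itemize}
\item on a common resolution, the pullback of $K_Z+\Theta$ is at least the pullback of $K_S+\Theta_S$;
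\item $K_S+\Theta_S\sim_\QQ\psi^*L$, with $L$ nef over $B$.
\end{itemize}
\end{lemm}
\begin{proof}
Let $t$ be the least real number for which $K_Z+\Theta$ is pseudoeffective over $B$. This divisor is then not big over $B$. By \cite{BCHM} it has a $\QQ$-factorial minimal model over $B$ on which it is relatively semiample. Let $T$ be the ample model, so that $\dim T<\dim Z$. On the minimal model $K+\Theta_0\equiv-t\Theta_1$ is not pseudoeffective over $T$. Hence a $(K+\Theta_0)$-MMP with scaling over $T$ ends with a Mori fibre space $\psi:S\to Z'$, and all its steps are $(K+\Theta)$-trivial. Intersecting $K_S+\Theta_S$ with a curve in a fibre of $\psi$ shows that $t$ is rational. Finally, $K_S+\Theta_S$ is pulled back from a divisor on $T$ which is ample over $B$.
\end{proof}

\noindent From now on $B$ is a smooth projective variety and $\Delta\subset B$ is a smooth prime divisor. For a contraction $Z\to B$ we denote by $V(Z)$ the sum of the prime divisors of $Z$ which are split over $\Delta$.

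\begin{prop}\label{induction}
Given integers $n,r$ and rational numbers $\varepsilon,a\in(0,1]$, there is a rational $\delta>0$, independent of $B$ and $\Delta$, with the following property. Let $\pi:Z\to B$ be a contraction, with $Z$ $\QQ$-factorial of dimension at most $n$, whose general fibre is rationally connected of dimension at most $r$. Let $(Z,\Theta)$ be an $\varepsilon$-lc pair such that $\Theta$ is big over $B$, $K_Z+\Theta$ is pseudoeffective over $B$, and $\Theta\succeq aV(Z)$. Then
\[
K_Z+\Theta\succeq\pi^*(K_B+\delta\Delta).
\]
\end{prop}
\begin{proof}
We use induction on $r$, and we may assume $\varepsilon\leq\frac12$. If $\pi$ is birational, then $V(Z)$ is the strict transform of $\Delta$. Since $(B,a\Delta)$ is canonical, we get $K_Z+\Theta\succeq K_Z+aV(Z)\geq\pi^*(K_B+a\Delta)$. So let the general fibre have positive dimension. We first bring ourselves to the situation of Lemma \ref{mmp}, distinguishing two cases.

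Suppose that $K_Z+\frac12\Theta$ is not pseudoeffective over $B$. Then we apply Lemma \ref{mmp} on $\widetilde Z=Z$ with $\Theta_0=\Theta_1=\frac12\Theta$.

Suppose instead that it is pseudoeffective over $B$. Let $\mu:\widetilde Z\to Z$ be a log resolution of $(Z,\Theta+\pi^*\Delta)$, and put $\Theta_0=\frac a2V(\widetilde Z)$. Let $\Theta_1$ be the strict transform of the horizontal part of $\frac12\Theta$, plus all horizontal $\mu$-exceptional divisors taken with coefficient $1-\varepsilon$. The pair $(\widetilde Z,\Theta_0+\Theta_1)$ is log smooth with coefficients at most $1-\varepsilon$, so it is $\varepsilon$-lc. On the generic fibre over $B$ we have $K_{\widetilde Z}+\Theta_1\geq\mu^*(K_Z+\frac12\Theta)$, and the support of $\Theta_1$ contains that of $\mu^*\Theta$. On the other hand $K_{\widetilde Z}+\Theta_0$ is not pseudoeffective over $B$, because $\Theta_0$ is vertical and the general fibre is smooth and rationally connected. So Lemma \ref{mmp} applies again.

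In both cases the resulting boundary $\widetilde\Theta=\Theta_0+t\Theta_1$ is $\varepsilon$-lc and satisfies $\widetilde\Theta\succeq\frac a2V(\widetilde Z)$. Its pushforward to $Z$ is at most $\Theta$ in the first case, and at most $\frac a2V(Z)+\frac12\Theta\preceq\Theta$ in the second. It is therefore enough to prove the inequality for $K_{\widetilde Z}+\widetilde\Theta$. Let $\psi:S\to Z'$, $\Theta_S$ and $L$ be given by Lemma \ref{mmp}, and let $\pi':Z'\to B$ be the induced contraction. By that lemma it suffices to show
\begin{equation}\label{goal}
L\succeq\pi'^*(K_B+\delta\Delta).
\end{equation}

The pair $(S,\Theta_S)$ is $\varepsilon$-lc and satisfies (\ref{setting}) with $\Lambda=L-K_{Z'}$. By pushforward, $\Theta_S\succeq\frac a2V(S)$. A divisor of $S$ which is split over a component of $V(Z')$ is a component of $V(S)$. Hence Proposition \ref{onestep} gives
\[
\Lambda\succeq a'V(Z'),\qquad a'=a'(n,\varepsilon,a/2).
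\]
By Theorem \ref{shokurov}, $\Lambda\sim_\QQ B_{Z'}+M_{Z'}$ defines a generalized $\varepsilon'$-lc pair. Let $A$ be any ample $\QQ$-divisor on $Z'$. On a resolution of $Z'$, the sum of the nef part and the pullback of $A$ is nef and big. So it is $\QQ$-linearly equivalent to an ample divisor plus an arbitrarily small multiple of a fixed effective divisor. We represent the ample divisor by a general member with small coefficients, push forward, and add $B_{Z'}$. This yields $\Theta'\sim_\QQ\Lambda+A$ such that $(Z',\Theta')$ is $\frac{\varepsilon'}2$-lc.

The divisor $\Theta'$ is big, $\Theta'\succeq a'V(Z')$, and $K_{Z'}+\Theta'\sim_\QQ L+A$ is ample over $B$. The general fibre of $\pi'$ is dominated by that of $\pi$, so it is rationally connected, and it has dimension less than $r$. By induction $L+A\succeq\pi'^*(K_B+\delta\Delta)$, where $\delta$ depends only on $n$, $r-1$, $\varepsilon'/2$ and $a'$. Letting $A$ tend to zero we obtain (\ref{goal}).
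\end{proof}

\noindent The form in which we shall use this is the following analogue of Sarkisov's theorem.

\begin{thm}\label{thmadjoint}
For every $n$ there is $\delta(n)>0$ with the following property. Let $\pi:W\to B$ be a contraction of smooth projective varieties with rationally connected general fibre and $\dim W\leq n$. Let $\Delta\subset B$ be a smooth prime divisor over which no prime divisor of $W$ is split. If $M$ is a base point free divisor on $W$ which is big over $B$, then for all large integers $c$
\[
K_W+cM\succeq\pi^*\big(K_B+\delta(n)\Delta\big).
\]
\end{thm}
\begin{proof}
For large $c$ the divisor $K_W+cM$ is big over $B$. Let $\Theta$ be one half of a general member of $|2cM|$. Since $V(W)=0$, Proposition \ref{induction} applies with $r=n$, $\varepsilon=\frac12$ and $a=1$.
\end{proof}

\section{The degree of irrationality of the towers}\label{secirr}

\noindent We now return to diagram (\ref{bigdiagram}). The next lemma plays the two projections of $Y_{j-1}$ against each other. It is essential that its numerical hypothesis involves $Y$ only through $n$ and $d$.

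\begin{lemm}\label{twoprojections}
Let $Y$ be a smooth projective variety of dimension $n'$, with $2\leq n'\leq n$, and let $f:Y\to\PP^{n'}$ be a surjective morphism of degree $d$. Let $\pi:Y\to B$ be a contraction with rationally connected general fibre onto a smooth variety of positive dimension. Assume that $(f,\pi)$ is birational onto its image. Let $H$ be very ample on $B$ and let $\Delta\in|sH|$ be a smooth prime divisor. If
\[
K_B+\big(\delta(n)s-2d\big)H
\]
is ample, then some prime divisor of $Y$ is split over $\Delta$.
\end{lemm}
\begin{proof}
Suppose not. Let $o\in\PP^{n'}$ be a general point and $W$ the blow-up of $Y$ at the $d$ points of $f^{-1}(o)$. These points do not lie over $\Delta$, so no divisor of $W$ is split over $\Delta$. Projection from $o$ gives a morphism $W\to\PP^{n'-1}$. Let $M$ be the pullback of a hyperplane and $C$ a general fibre. Then $C$ is isomorphic to the preimage of a general line $\ell$ under $f$, so by Bertini's theorem it is a smooth irreducible curve. If $g$ is its genus, we have
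\[
M\cdot C=0,\qquad K_W\cdot C=2g-2 .
\]
Put $e=H\cdot\pi_*C=\pi^*H\cdot(f^*\cO(1))^{n'-1}$. This number is positive, because a general member of $\pi^*|H|$ is not contracted by $f$. Hence $W\to\PP^{n'-1}\times B$ is generically finite onto its image, and $M$ is big over $B$. As $C$ moves in a covering family, Theorem \ref{thmadjoint} gives
\[
2g-2=(K_W+cM)\cdot C\geq\big(K_B+\delta(n)sH\big)\cdot\pi_*C>2de .
\]

On the other hand, $\pi$ separates the $d$ points of a general fibre of $f$, and therefore so does the rational function $u$ given by a general pencil in $|H|$. Thus $(f,u)$ maps $C$ birationally onto a curve in $\ell\times\PP^1$ whose projections have degrees $d$ and at most $e$. By adjunction on $\PP^1\times\PP^1$ we obtain Castelnuovo's inequality $g\leq(d-1)(e-1)$, a contradiction.
\end{proof}

\noindent We can now prove the main result.

\begin{thm}\label{thmmain}
Let each of $q_1,\dots,q_k$ be a prime or $6$. Put $N=q_1\cdots q_k$ and $n=2+\sum\varphi(q_j)$, and fix integers $d_0\geq N$ and $m_0\geq0$. There is a tower of type $(q_1,\dots,q_k)$ whose total space $X$ has the following property for all $0\leq m\leq m_0$. A positive integer $d\leq d_0$ is the degree of a dominant rational map $X\times\PP^m\dashrightarrow\PP^{n+m}$ if and only if $N$ divides $d$. In particular, $X$ is a unirational $n$-fold and
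\[
\irr(X)=\irr(X\times\PP^m)=N .
\]
\end{thm}
\begin{proof}
Put $\delta=\delta(n+m_0)$ and suppose that $\KK_{j-1}$ has been constructed. For each prime $p\mid q_j$ choose a smooth projective model $B_{j,p}$ of $\KK_{j-1}^{(q_j/p)}$, a very ample divisor $H_{j,p}$ on it, and a positive integer $s_{j,p}$ such that
\begin{equation}\label{choice}
K_{B_{j,p}}+(\delta s_{j,p}-6d_0)H_{j,p}\quad\text{is ample.}
\end{equation}
By Lemma \ref{existence} there is a floor $F_j$ of type $q_j$ which, for each $p$, is $p$-ramified along a smooth prime divisor $\Delta_{j,p}\in|s_{j,p}H_{j,p}|$. We set $\KK_j=\KK_{j-1}(F_j)$.

Let $\Omega$ be the function field of $X\times\PP^m$. A map of degree $d\leq d_0$ to $\PP^{n+m}$ corresponds to a purely transcendental subfield $\MM\subset\Omega$ of index $d$. The composita $\LL_j=\MM\cdot\KK_j$ form a chain
\[
\MM\subset\LL_0\subset\LL_1\subset\dots\subset\LL_k\subset\Omega .
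\]
To see that $N$ divides $d$, it suffices to show that every prime $p\mid q_j$ divides $[\LL_j:\LL_{j-1}]$, because $q_j$ is squarefree.

Put $r=q_j/p\leq3$. The field $\LL_{j-1}^{(r)}$ is the compositum of $\MM$ and $\KK_{j-1}^{(r)}$, and it has degree at most $3d_0$ over $\MM$. Choose a smooth projective model $Y$ of this field on which the induced maps $f:Y\to\PP^{n+m}$ and $\pi:Y\to B_{j,p}$ are morphisms. Then $(f,\pi)$ is birational onto its image and $\deg f\leq3d_0$. The field $\Omega^{(r)}$ is the function field of a geometrically integral variety over $\KK_{j-1}^{(r)}$, which is geometrically rational by Proposition \ref{upper}. This variety dominates the generic fibre of $\pi$. So $\pi$ is a contraction whose general fibre is unirational, hence rationally connected.

By (\ref{choice}) and Lemma \ref{twoprojections}, some divisor of $Y$ is split over $\Delta_{j,p}$. Since $F_j$ has a point over $\KK_j\subset\LL_j$, Lemma \ref{divisibility} shows that $p$ divides $[\LL_j:\LL_{j-1}]$, as required.

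Conversely, by Proposition \ref{upper} there is a dominant map $X\times\PP^m\dashrightarrow\PP^{n+m}$ of degree at most $N$. By what we have just proved its degree is exactly $N$. Raising one affine coordinate of $\PP^{n+m}$ to a power, we obtain all multiples of $N$.
\end{proof}

\begin{cor}\label{cormain}
\begin{enumerate}
\item For every $n\geq3$ there is a birational involution of $\PP^n$ whose quotient has degree of irrationality $2^{n-2}$.
\item For every $k\geq1$ there are unirational varieties of dimensions $2k+2$ and $2k+3$ with degrees of irrationality $6^k$ and $2\cdot6^k$ respectively.
\item Each of the numbers $2,3,4,6$ is the degree of irrationality of a unirational fourfold.
\item If $N=p_1\cdots p_k$ with $p_j$ primes, not necessarily distinct, then there are unirational varieties with degree of irrationality $N$ in every dimension $n\geq2+\sum(p_j-1)$.
\end{enumerate}
\end{cor}
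\begin{proof}
For (1) take the type $(2,\dots,2)$; the quadratic extension $\KK_k^{(2)}$ is purely transcendental over $\CC$ by Proposition \ref{upper}. For (2) take the types $(6,\dots,6)$ and $(6,\dots,6,2)$. For (4) take the type $(p_1,\dots,p_k)$ and multiply by a projective space. Assertion (3) is contained in (2) and (4).
\end{proof}

\begin{rem}
The number $\delta(n)$ comes from boundedness theorems, so we obtain no explicit value for the degrees $s_{j,p}$. We do not know whether the degree of irrationality of rationally connected $n$-folds can grow faster than exponentially. In dimension three our construction gives only the value $2$, and it does not decide whether a rationally connected threefold can have degree of irrationality greater than $3$.
\end{rem}

\end{document}
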